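\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\sA}{\mathscr A}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bO}{\mathbf O}
\newcommand{\one}{\mathbf 1}
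\newcommand{\pt}{\mathrm{pt}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Mbar}{\overline{\mathcal M}}

\title[Seiberg--Witten limit for compact Calabi--Yau threefolds]{Seiberg--Witten limit for compact K3-fibered Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gromov--Witten (GW) potentials of the Calabi--Yau hypersurfaces of degree $12$ in $\PP(1,1,2,2,6)$ and of degree $8$ in $\PP(1,1,2,2,2)$ reduce, at the point of enhanced gauge symmetry, to Nekrasov's free energies for pure $SU(2)$ gauge theory. This holds in every genus and at every instanton order. In genus zero it is the point particle limit of Kachru, Klemm, Lerche, Mayr and Vafa.

The proof realizes the threefold as a fixed component of a five-dimensional master space. Localization gives a recursion in the genus for the leading singularities, and we show that local $\PP^1\times\PP^1$ satisfies the same recursion.
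\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1995 Kachru, Klemm, Lerche, Mayr and Vafa \cite{KKLMV} found the Seiberg--Witten solution of pure $SU(2)$ gauge theory inside the genus zero GW potential of a compact K3-fibered Calabi--Yau threefold. The series counting rational curves of degree $k$ over the base is singular at a special value of the fiber volume. Its leading pole is the $k$-instanton term of the Seiberg--Witten prepotential \cite[(2.8)]{KKLMV}. Heterotic/type II duality predicts the same in every genus, with Nekrasov's free energies \cite{Nek} in place of the prepotential; see for instance \cite[Section~6]{GKMW}.

For $k=0$ the higher genus singularity was computed on the heterotic side in \cite{AGNT}, and the invariants themselves are now known through Noether--Lefschetz theory \cite{MP,PT}. For $k>0$ there are B-model computations up to genus four \cite{HK} and modular formulas in genus zero \cite{DPS}. The noncompact version of the prediction is geometric engineering \cite{KKV,KMT}, which is a theorem for local $\PP^1\times\PP^1$ \cite{IK,EK,Zhou}. There the gauge symmetry comes from a shrinking ruled surface. In the compact two-parameter models no curve shrinks: the singular point lies at finite volume, on the boundary of the domain of convergence. We know of no earlier proof for these models when $g\ge2$ and $k\ge1$.

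\medskip

We prove the prediction for all $g$ and $k$, for both two-parameter K3 fibrations of \cite{CDFKM}. If the threefold $X$ has equation $\mathsf f=0$, our master space is the projective orbifold
\[
W=\{u_+u_-=\mathsf f\},
\]
on which $\CC^*$ acts by scaling $u_+$ and $u_-$ inversely. The fixed locus consists of $X$ and two gerbes over the base $\PP^1$. In each base degree the correlators of $W$ are polynomials, so the singularities of the fixed components cancel in the localization formula. This determines the leading singularity of the genus $g$ potential of $X$ from lower genera. We show that the resulting recursion does not depend on $X$:
\[
X_8,\ X_{12}\ \xrightarrow{\ \text{localization}\ }\ \text{one recursion for the leading poles}\ \xleftarrow{\ \text{localization}\ }\ \text{local }\PP^1\times\PP^1 .
\]

Polynomiality of a master theory was used in this subject by Chang, Guo and Li \cite{CGL}. We use two further techniques from the proof of the conifold gap by Chang, Guo, You and Zhang \cite{CGYZ}. One is to transfer poles between a compact threefold and a solvable local one through their master spaces. The other is to remove some components of the propagator by a regular transformation. Two branches of the conifold locus meet at our singular point, and the periods defining the GW frame are singular there. Consequently the graphs with edges do not vanish, and we compare them one by one.

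\subsection{The Seiberg--Witten limit for two-parameter K3 fibrations}\label{sec:conj}

Let $d\in\{4,6\}$ and $w=d-3$. Let $X_{2d}$ be the crepant resolution of a general hypersurface of degree $2d$ in $\PP(1,1,2,2,2w)$. Its nef cone is generated by $H=c_1(\cO(2))$ and the class $L$ of a K3 fiber, and $\kappa:=H^2L=d/w$. Write $N_{g,j,k}$ for the genus $g$ GW invariant of the class $\beta$ with $H\cdot\beta=j$ and $L\cdot\beta=k$. Omitting $\beta=0$, put
\[
F_{g,k}(t_1)=\sum_{j\ge0}N_{g,j,k}\,e^{jt_1},\qquad F_g=\sum_{k\ge0}F_{g,k}(t_1)\,e^{kt_2}.
\]
The \emph{Seiberg--Witten point} is $e^{t_2}=0$, $t_1=t_c:=-2\pi\sqrt{2/\kappa}$. For $X_{12}$ it is the point $T=i$ of \cite{KKLMV}. With $C=d^d/w^w$ and $c_j=C^{-j}(dj)!/(j!^3(wj)!)$, define
\[
I_c=\sum_{j\ge0}c_j,\qquad \sigma_c=\frac2{I_c}\sum_{j\ge1}c_j\Big(1+\frac12+\dots+\frac1j\Big),\qquad K=\frac{4\kappa^2e^{-\sigma_c}}{I_c^4}.
\]
The gauge theory parameters are
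\begin{equation}\label{eq:aL}
a=\sqrt{-2\kappa}\,(t_c-t_1),\qquad \Lambda^4=Ke^{t_2}.
\end{equation}

Nekrasov's partition function is the following sum over pairs of Young diagrams, in which $a_1-a_2=a$:
\begin{equation}\label{eq:Z}
Z=\sum_{Y_1,Y_2}\Lambda^{4(|Y_1|+|Y_2|)}\prod_{i,i'=1}^2\ \prod_{s\in Y_i}
\Big(a_i-a_{i'}+\hbar\big(\mathrm{arm}_{Y_i}(s)+\mathrm{leg}_{Y_{i'}}(s)+1\big)\Big)^{-2}.
\end{equation}
It defines rational numbers $f_{g,k}$ by
\[
\log Z=\sum_{g\ge0}\sum_{k\ge1}(-\hbar^2)^{g-1}f_{g,k}\,\Lambda^{4k}a^{2-2g-4k}.
\]
The perturbative coefficients are $f_{g,0}=-|B_{2g}|/(g(2g-2))$ for $g\ge2$, where $B_{2g}$ is the Bernoulli number.

\begin{conjecture}[Seiberg--Witten limit]\label{conj}
Let $r=2g-2+4k>0$. Then $F_{g,k}$ converges for $\operatorname{Re}t_1<t_c$, and
\[
\lim_{t_1\to t_c}a^{r}F_{g,k}(t_1)\,e^{kt_2}=f_{g,k}\,\Lambda^{4k}.
\]
\end{conjecture}

The prediction is usually stated up to the two constants in \eqref{eq:aL}. Their values come out of the proof.

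\subsection{The universality theorem}

We define $F_{g,k}$ for local $\PP^1\times\PP^1$ in the same way, with $(j,k)$ the bidegree. In \eqref{eq:aL} we then take $\kappa=-\frac12$, $t_c=0$ and $K=1$.

\begin{theorem}\label{thm:univ}
Let $r=2g-2+4k>0$. For $X_8$, $X_{12}$ and local $\PP^1\times\PP^1$, the series $F_{g,k}$ converges for $\operatorname{Re}t_1<t_c$. At $t_c$ the function $K^{-k}F_{g,k}$ has an asymptotic expansion in $a^{-r}\,\CC[\log a][[a]]$. The coefficient of $a^{-r}$ is the same in the three cases.
\end{theorem}

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} holds for $X_8$ and $X_{12}$. Moreover, for fixed $g,k$ with $r=2g-2+4k>0$ there is an $M$ such that, as $j\to\infty$,
\[
N_{g,j,k}=e^{2\pi j\sqrt{2/\kappa}}\left(\frac{f_{g,k}\,K^k}{(-2\kappa)^{r/2}\,(r-1)!}\,j^{r-1}+O\big(j^{r-2}(\log j)^M\big)\right).
\]
\end{theorem}

\begin{example}
The first two terms of \eqref{eq:Z} give $f_{0,1}=-2$, $f_{g,1}=0$ for $g>0$, and $f_{g,2}=(-1)^{g-1}(3g+5)$. So for $X_{12}$, in every genus,
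\[
N_{g,j,2}\sim\frac{(3g+5)K^2}{4^{g+3}(2g+5)!}\,j^{2g+5}e^{2\pi j}.
\]
\end{example}

\begin{remark}
As in \cite[(2.8)]{KKLMV}, the limit is taken at each instanton order separately. We make no claim of uniformity in $g$ or $k$. The three-parameter model of \cite{KKLMV} is not treated here.
\end{remark}

Section~\ref{sec:master} constructs the master spaces and gives their localization formula. Section~\ref{sec:genus0} computes the leading behavior of the genus zero data in that formula. Section~\ref{sec:prop} modifies the propagator and proves Theorem~\ref{thm:univ}. Section~\ref{sec:final} deduces Theorem~\ref{thm:main}.

\section{The master space}\label{sec:master}

\subsection{The three geometries}

For $X=X_{2d}$ put $m=d/2$. Consider homogeneous coordinates with the following $\CC^*$-equivariant divisor classes, $\lambda$ being the equivariant parameter:
\[
\begin{array}{c|c|c|c|c}
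s_1,s_2&u_0&u_1,u_2&u_3&u_\pm\\ \hline
L&H-2L&H&wH&mH\pm\lambda
\end{array}
\]
They define a projective toric stack, on which neither all the $s_i$ nor all the $u_i$ vanish. Let $W$ be the hypersurface
\[
u_+u_-=\mathsf f:=u_0^d(s_1^{2d}+s_2^{2d})+u_1^d+u_2^d+u_3^{d/w}.
\]
It is smooth, and $c_1(W)=2mH$. The fixed components are the Fermat member $X=\{u_\pm=0\}$ of our family, and
\[
B_\pm=\{u_0=\dots=u_3=u_\mp=0\}\cong\PP^1\times B\ZZ_m .
\]
We have $H|_{B_\pm}=\mp\lambda/m$. For these two threefolds put $P=H$.

The third threefold is $X_\loc=\PP(\cO\oplus\cO(-2,-2))$ over $\PP^1\times\PP^1$. Here we put $m=1$ and let $W$ be the same bundle over $\PP^3\times\PP^1$. The coordinates of $\PP^3$ have classes $H,H,H+\lambda,H-\lambda$, and $L$ is the point class of the second factor. Let $D$ and $h=D+2H+2L$ be the negative and positive sections, so that $Dh=0$. We keep only the curve classes with $h\cdot\beta=0$. As $h$ is nef, this is a specialization of the Novikov variables. Nonconstant curves in these classes lie in $D$. Hence their invariants in $X_\loc$ are those of local $\PP^1\times\PP^1$, and $c_1(W)\cdot\beta=2mj$ again. Put
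\[
P=H-\tfrac12h=-L-\tfrac12D,\qquad\text{so that}\qquad P\cdot\beta=j,\quad P^2L=-\tfrac12=\kappa .
\]
The fixed components are $X_\loc$, two lines $B_\pm\subset D$, and two lines in $h$. No nonconstant curve meets the last two. They split off as a direct summand of everything below, and we ignore them.

From now on $X$ is any of the three threefolds. In each case the normal bundle of $X$ in $W$ has Chern roots $mH\pm\lambda$. We specialize $\lambda$ to a nonzero complex number, chosen in \eqref{eq:norm}.

\subsection{The $I$-functions}

Consider a GW theory with Chen--Ruan state space $\sH$ and pairing $\eta$. Let $\Omega^\tau_{g,n}$ be its cohomological field theory shifted to $\tau\in\sH$, and define the fundamental solution by
\[
\eta(S_\tau(z)\gamma,\gamma')=\eta(\gamma,\gamma')+\big\langle\!\big\langle\gamma,\tfrac{\gamma'}{z-\psi}\big\rangle\!\big\rangle_{0,\tau}.
\]
We absorb the Novikov variables in $\tau$ by the divisor equation. For a derivation $\partial$ of the parameters put $z\nabla=z\partial+(\partial\tau)\star$. Then $\partial\circ S_\tau=S_\tau\circ\nabla$. Also $S_\tau$ preserves the pairing
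\[
(f,f')=\eta(f(-z),f'(z)).
\]

Write $(\nu)_n=\prod_{i\le n}(\nu+iz)/\prod_{i\le0}(\nu+iz)$, where $i$ runs over $n+\ZZ$. For $X_{2d}$ and $X_\loc$ respectively, put
\[
I_{j,k}=\frac{(dH)_{dj}}{(L)_k^2\,(H-2L)_{j-2k}\,(H)_j^2\,(wH)_{wj}},\qquad
I_{j,k}=\frac1{(L)_k^2\,(H)_j^2\,(D)_{-2j-2k}}.
\]
With $\tilde q=(-\lambda^2)^mq$, the $I$-functions are
\begin{align*}
I^X&=q^{P/z}y^{L/z}\sum_{j,k\in\ZZ_{\ge0}}q^jy^kI_{j,k},\\
I^W&=\tilde q^{P/z}y^{L/z}\sum_{j\in\frac1m\ZZ_{\ge0}}\ \sum_{k\in\ZZ_{\ge0}}\frac{\tilde q^jy^kI_{j,k}}{(mH+\lambda)_{mj}(mH-\lambda)_{mj}}\,\one_{\langle-j\rangle}.
\end{align*}
The bundle $\cO(dH)$ is globally generated and pulled back from the coarse space. So the mirror theorems for toric varieties and for convex hypersurfaces in toric stacks apply \cite{Giv98,CCIT,KKP}. They give
\begin{equation}\label{eq:mirror}
I^X=I_0\,S^X_t\one,\qquad I^W=S^W_\tau\one .
\end{equation}
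Here $I_0$ is a scalar series and $t=t_1P+t_2L$, where $t_1-\log q$ and $\sigma:=t_2-\log y$ are power series. The terms of $I^W$ with $j>0$ are $O(z^{-2})$. Therefore $\tau-P\log\tilde q-L\log y$ is a divisor class depending only on $y$.

\begin{lemma}\label{lem:poly}
All ancestor correlators of $W$ at $\tau$ lie in $\CC[q^{1/m}][[y]]$.
\end{lemma}
\begin{proof}
The shift only multiplies the Novikov variables by series in $y$. Take the insertions in nonlocalized equivariant cohomology. The moduli spaces are proper, and their virtual dimension is $2mj$ plus a bounded term. For large $j$ it exceeds the degree of the integrand.
\end{proof}

Put $x=Cq$, where $C=4$ for $X_\loc$, and put $\theta=x\partial_x$ and $\rho=L/z$. For either $I$-function let $I^\circ=(y^{-\rho}I)|_{y=0}$. Comparing $I_{j,k}$ with $I_{j,0}$ gives
\begin{equation}\label{eq:B}
I=y^\rho\,\fB(\theta)I^\circ,\qquad \fB(\theta)=\sum_{k\ge0}\frac{y^k\,\fB_k(\theta)}{\prod_{i=1}^k(\rho+i)^2}.
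\end{equation}
Comparing $I_{j+1,0}$ with $I_{j,0}$ gives
\begin{gather}
\big(\mathfrak p(\theta)-x\,\mathfrak q(\theta)\big)I^{X,\circ}=\mathfrak p(P/z)\,q^{P/z},\label{eq:PFX}\\
\Big(\mathfrak p(\theta)\prod_{i=0}^{m-1}\big(1-\lambda^{-2}z^2(m\theta-i)^2\big)-x\,\mathfrak q(\theta)\Big)I^{W,\circ}\big|_{B_\pm}=0.\label{eq:PFW}
\end{gather}
The polynomials in these formulas are listed below. The common degree of $\mathfrak p$ and $\mathfrak q$ is $\mathsf n$, and the leading coefficient of $\fB_k$ is $\epsilon^k$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c}
&\mathfrak p&\mathfrak q&\fB_k&\mathsf n&\epsilon\\ \hline
X_{2d}&\theta^2(\theta-2\rho)&(\theta+\frac1d)(\theta+\frac12)(\theta+1-\frac1d)&\prod_{i=0}^{2k-1}(\theta-2\rho-i)&3&1\\
X_\loc&\theta^2&(\theta+\rho)(\theta+\rho+\frac12)&\prod_{i=0}^{2k-1}(2\theta+2\rho+i)&2&4
\end{array}
\]

\subsection{Localization as a graph sum}

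The theory of $\PP^1\times B\ZZ_m$ is a direct sum of $m$ copies of the theory of $\PP^1$, indexed by the characters of $\ZZ_m$, with the pairing rescaled \cite{JK,AJT}. We absorb the rescaling in the operator $U$ below. The fixed locus thus consists of $2m+1$ \emph{blocks}: the threefold $X$, and $2m$ copies of $\PP^1$, indexed by $\alpha$. Let $\sH$ now denote the sum of their state spaces.

Suppose that each block is given a shift and a vector $v(z)=c\,\one+v'(z)$, with $c$ invertible and $v'(0)$ of positive degree. For $2g-2+n>0$ its \emph{vertex correlators} are
\begin{equation}\label{eq:vertex}
\langle f_1,\dots,f_n\rangle_g=\sum_{l\ge0}\frac{c^{2-2g-n-l}}{l!}\int_{\Mbar_{g,n+l}}\Omega_{g,n+l}\big(f_1,\dots,f_n,zv',\dots,zv'\big),
\end{equation}
where $z=-\psi_i$ in the $i$-th insertion. Let $V(z,z')\in\sH^{\otimes2}[[z,z']]$ be graded symmetric. We write $\cG_g^V(f_1,\dots,f_n)$ for the sum over connected stable graphs of genus $g$ with vertices labeled by blocks. The vertices carry \eqref{eq:vertex}, the edges carry $V$, the legs carry the $f_i$, and each graph is divided by its number of automorphisms.

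Let $\Gamma$ be the quantum Riemann--Roch operator of the normal bundles \cite{CG,Tseng}, taken from the twisted to the untwisted theory. It is independent of $q$ and $y$, and it acts by multiplication on each sector. On $X$ it equals $\exp(\mathfrak g(mH+\lambda)+\mathfrak g(mH-\lambda))$, where
\[
\mathfrak g(\nu)=\frac{\nu-\nu\log\nu}z-\frac12\log\nu-\sum_{l\ge1}\frac{B_{2l}}{2l(2l-1)}\Big(\frac z\nu\Big)^{2l-1},\qquad \mathfrak g(\nu+z)-\mathfrak g(\nu)=-\log(\nu+z).
\]

\begin{theorem}[Givental's localization formula]\label{thm:loc}
There are shifts $\tau_X,\tau_\alpha$ and an operator $U(z)\in\operatorname{Hom}(\sH_W,\sH)[[z]]$ such that
\begin{equation}\label{eq:birk}
\Gamma(z)\,S^W_\tau(z)=\Big(S^X_{\tau_X}(z)\oplus\bigoplus_\alpha S^{\PP^1}_{\tau_\alpha}(z)\Big)U(z).
\end{equation}
Here the left side is restricted to the fixed locus and expanded at $z=0$ in each Novikov degree. With
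\[
v=U\one,\qquad V=\frac{(U(z)\otimes U(z'))\,\eta_W^{-1}-\eta^{-1}}{z+z'},
\]
the genus $g$ ancestor correlator of $W$ with insertions $\gamma_i(-\psi_i)$ is $\cG_g^V(U\gamma_1,\dots,U\gamma_n)$.
\end{theorem}

\begin{proof}
The formula is due to Givental \cite{Giv01}. For nonisolated fixed loci it is proved in \cite[Section~3]{CGT} and \cite[Section~3]{CGL}, for particular targets. We recall the argument to show that it needs no description of the one-dimensional orbits.

Cut a fixed stable map at each node which joins a component mapped into the fixed locus to a component that is not. The smoothing of such a node has nonzero weight, so the node persists along the fixed locus of the moduli space. The pieces are stable maps to the fixed locus and chains of rational covers of orbit closures. The virtual localization formula \cite{GP,Liu} factors over the pieces, apart from the node smoothing terms. Pieces of the first kind contribute invariants twisted by the inverse Euler class of the normal bundle.

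Call a piece \emph{essential} if it survives when the map and the $\tau$-markings are forgotten and the curve is stabilized. Such a piece is of the first kind. The rest of the curve consists of rational trees. A tree either hangs from an essential piece, or joins one to a marking, or joins two points of essential pieces. Summing the trees of each type gives a tail series, a leg series and an edge series in the cotangent classes of the essential pieces. We obtain a sum over stable graphs whose vertices are twisted descendant correlators with arbitrarily many tail insertions. By the ancestor--descendant relation \cite[Appendix~2]{CG}, these vertices take the form \eqref{eq:vertex}. The shift and the vector $v$ are those for which $zS^{\mathrm{tw}}v$ is the point of the twisted cone over the tail series, and each insertion $f$ is replaced by $[(S^{\mathrm{tw}})^{-1}f]_+$.

To identify the three series, localize the genus zero functions
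\[
S^W\one,\qquad S^W\gamma,\qquad\big((S^W(z)\otimes S^W(z'))\eta_W^{-1}-\eta_W^{-1}\big)/(z+z').
\]
Their descendant denominators $z-\psi$ have the form of node smoothing terms. Hence the loci on which the descendant markings lie on orbit covers reproduce the tail, leg and edge series. On the other loci such a marking lies on a piece of the first kind, and summing over that piece produces $S^{\mathrm{tw}}$. This proves the theorem for the twisted theories, with $\Gamma$ omitted. Quantum Riemann--Roch, conjugated by the ancestor--descendant relation, expresses the twisted vertices by a graph sum of the same shape in the untwisted ones; see \cite[Section~2.2]{CGYZ}. Composing the two graph sums multiplies their operators $U$.
\end{proof}

By \eqref{eq:birk}, $U$ preserves $(\,,\,)$ and commutes with $z\nabla$. On each block, the shift and $v$ are the unique solution of $\Gamma I^W=Sv$ with $v$ a power series in $z$. This follows by induction on the Novikov degree.

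Two changes of normalization will be used. Multiplying $v$ by a nonzero constant multiplies each $\cG_g^V$ by a nonzero constant. Changing the sign of $U$ on one block changes no graph sum. Both facts hold because \eqref{eq:vertex} is homogeneous of degree $2-2g-n$ in $v$.

\section{Genus zero data at the Seiberg--Witten point}\label{sec:genus0}

\subsection{Weights}

Put $\Delta=1-x$, and let $I_0^\circ,t^\circ,\sigma^\circ$ be the values of $I_0,t_1,\sigma$ at $y=0$. For $X_\loc$,
\[
I_0=1,\qquad e^{t^\circ}=\frac{1-\sqrt\Delta}{1+\sqrt\Delta},\qquad\sigma^\circ=t^\circ-\log q .
\]
For $X_{2d}$ we use the following classical facts \cite{CDFKM,LY}. By Clausen's formula $I_0^\circ={}_2F_1(\frac1{2d},\frac{d-1}{2d};1;x)^2$, and $T=t^\circ/2\pi i$ is the Schwarz map of this hypergeometric equation. It sends $x\in\CC\setminus[1,\infty)$ biholomorphically onto
\begin{equation}\label{eq:domain}
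\{\,|\operatorname{Re}T|\le\tfrac12,\ |T|>\sqrt{2/\kappa}\,\}\cup\{i\infty\}
\end{equation}
in the upper half plane, with the vertical sides identified. In particular $I_0^\circ$ has no zeros there. In all three cases the Wronskian formula gives
\begin{equation}\label{eq:wr}
\theta t^\circ=\frac1{I_0^\circ\sqrt\Delta},\qquad\text{and}\qquad t^\circ(1)=t_c.
\end{equation}
Let $I_c$ and $\sigma_c$ be the values of $I_0^\circ$ and $\sigma^\circ$ at $x=1$. For $X_{2d}$ they are the constants of Section~\ref{sec:conj}. Define
\begin{equation}\label{eq:norm}
b=\frac{2\sqrt{-2\kappa}}{I_c},\qquad\sqrt\delta=b\sqrt\Delta,\qquad\mu=\frac{\epsilon b^4}{16}\,y,\qquad\lambda^2=m^3b^6 .
\end{equation}
Then $\theta=-(1-\Delta)b^2\partial_\delta$, and $\Lambda^4=\mu e^{\sigma-\sigma_c}$ in all three cases.

Put $\xi=x^{1/m}$ and $\mathbb D=\{\xi\in\CC:\xi^m\notin[1,\infty)\}$. Let $\sA$ be the ring of holomorphic functions on $\mathbb D$ which near $\xi=1$ belong to $\CC\{\Delta^{1/2}\}[\Delta^{-1},\log\Delta]$. It is closed under derivatives and primitives in $\xi$. Expansion at $\xi=1$ embeds $\sA[[y]]$ in
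\[
\sK=\CC[\log\delta]((\delta^{1/2}))[[y]].
\]
An element of $\sK$ is \emph{regular} if it lies in $\CC[[\delta,y]]$. A vector or a series in $z$ is regular if its coefficients are.

Put $A=-P/\sqrt{-2\kappa}$, so that $t=t_cP+aA+t_2L$ and $A^2L=-\frac12$. A basis of $H^2(X)$ is $A,L$, together with $h$ in the case of $X_\loc$. Let $A^\vee,L^\vee,h^\vee$ be the dual basis of $H^4(X)$. We assign the following \emph{weights}, which add under products and tensor products.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c||c|c|c|c|c|c||c|c}
\sqrt\delta&\log\delta&y&z&\one_X&A,h&L&L^\vee&A^\vee,h^\vee&\pt&\one_\alpha&L\one_\alpha\\ \hline
1&0&4&3&0&2&3&4&5&7&2&5
\end{array}
\]
The even part of $\eta^{-1}$ is homogeneous of weight $7$.

\begin{definition}
We write $f=\bO_n$ if every monomial of $f$ has weight at least $n$. The part of weight exactly $n$ is the \emph{leading part} $\bar f$; it may be zero. We call $f=\bO_n$ \emph{universal} if $\bar f$, written in $\delta$, $\mu$, $z$ and the above basis, is the same for the three threefolds. In particular it does not involve $h$ or $h^\vee$.
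\end{definition}

With $\wt\rho=0$, the operator $\fB(\theta)$ preserves weights, and its leading part is
\[
\bar\fB=\sum_{k\ge0}\frac{(16\mu)^k\,\partial_\delta^{2k}}{\prod_{i=1}^k(\rho+i)^2}.
\]
Using $\rho^2=0$, define two universal series of weight $1$ by
\[
\fa+\rho\,\fa_D=\bar\fB\,\delta^{1/2-2\rho},\qquad\fa=\sqrt\delta\,(1-4\mu\delta^{-2}-\cdots).
\]

\subsection{The genus zero potential}

The next lemma is the period computation of \cite{KKLMV}, in the form we need.

\begin{lemma}\label{lem:periods}
The functions $I_0^{\pm1}$, $t_1-\log q$, $\sigma$ and $\partial F_0/\partial t_i$ lie in $\sA[[y]]$. We have
\[
I_0=I_c+\bO_1,\qquad\sigma=\sigma_c+\bO_1,\qquad a=\fa+\bO_2,\qquad\Lambda^4=\mu+\bO_5 .
\]
Moreover $\partial_aF_0=c'+c''a-\frac12\fa_D+\bO_2$ for some constants $c',c''$.
\end{lemma}

\begin{proof}
Set $z=1$. In this proof weights refer only to the scalar coefficients. Equation \eqref{eq:PFX} is singular only at $x=0,1,\infty$. At $x=1$ its leading coefficient has a simple zero, its right side is holomorphic, and its only nonintegral exponent is $\frac12-2L$. So $I^{X,\circ}=\Phi_1+\Delta^{1/2-2L}\Phi_2$ with $\Phi_1,\Phi_2$ holomorphic at $\Delta=0$. By \eqref{eq:B} and \eqref{eq:mirror},
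\[
I_0\,e^{t_1P+\sigma L}\Big(1+\sum_{\beta\neq0}N_{0,\beta}\,e^{t\cdot\beta}(\beta-2\,\pt)\Big)=\fB(\theta)I^{X,\circ}=\Phi_1|_{\Delta=0}+\gamma\,(\fa+L\fa_D)+\bO_2
\]
for a constant class $\gamma$. This gives the first assertion. The components in $H^0$ and $H^2$ give the formulas for $I_0$, $\sigma$ and $\Lambda^4$. They also show that $a$ is a constant multiple of $\fa$ modulo $\bO_2$. The constant is $1$ by \eqref{eq:wr} and \eqref{eq:norm}.

Now divide by $I_0e^{t_cP+\sigma_cL}$. We get
\[
e^{aA+(\sigma-\sigma_c)L}\Big(1+\sum_{\beta\ne0}N_{0,\beta}\,e^{t\cdot\beta}(\beta-2\,\pt)\Big)=\gamma_0+\gamma_1\fa+\gamma_2L\fa_D+\bO_2,
\]
where $\gamma_0\in\one+H^{\ge4}$ and $\gamma_1-\gamma_2\in\CC\gamma_0$. Thus $\gamma_1$ and $\gamma_2$ have the same component in $H^2$, and it is $A$ modulo $L$. Pairing with $A$ gives the last formula.
\end{proof}

It follows that $\sK=\CC[\log a]((a))[[\Lambda^4]]$, with $\wt a=1$ and $\wt\Lambda^4=4$. Universality can be tested in either set of variables. By \eqref{eq:wr}, the flat derivations $\partial_a$ and $\partial_{t_2}$ preserve $\sA[[y]]$. Our goal is the statement
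\begin{equation*}\tag{$\mathrm U_g$}
\partial_a^i\partial_{t_2}^lF_g\ \text{ is }\ \bO_{2-2g-i}\ \text{ and universal whenever }\ 2g-2+i+l>0 .
\end{equation*}
Lemma~\ref{lem:periods} gives $(\mathrm U_0)$ for $i\ge1$. The case $i=0$ follows by integrating $\partial_a\partial_{t_2}F_0$ in $a$. Indeed the constant of integration is divisible by $\Lambda^4$, so it is $\bO_4$.

\subsection{The threefold block}\label{sec:X}

The moduli spaces of unmarked stable maps to $X$ have virtual dimension zero. By the unit and divisor axioms, the value of $\Omega^t_{g,n}$ on homogeneous classes can therefore be nonzero only in three cases.
\begin{enumerate}
\item[(a)] The genus is $0$ and at most two classes differ from $\one$. The value is their pairing.
\item[(b)] The genus is $1$ and all classes are $\one$. The value is $\chi(X)$.
\item[(c)] The classes other than $\one$ are $n'$ divisors, with $2g-2+n'>0$. The value is pulled back from a top degree class on $\Mbar_{g,n'}$. The integral of that class is the corresponding derivative of $F_g+F_g^{\mathrm{cl}}$. Here $F_0^{\mathrm{cl}}=t^3/6$, $F_1^{\mathrm{cl}}=-c_2(X)\cdot t/24$, and $F_g^{\mathrm{cl}}$ is constant for $g\ge2$.
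\end{enumerate}
A further shift by a multiple of $\pt$ does not change $\Omega$, and $S_{t+\tau_3\pt}=S_t\,e^{\tau_3\pt/z}$.

An ancestor integral with insertions $\gamma_iz^{k_i}$ vanishes unless $\sum(\deg\gamma_i+k_i-1)=0$, where $\deg$ is the complex degree. The number $\wt\gamma-3\deg\gamma$ is $0$ for $\gamma=\one,L$ and is $-1$ for $\gamma=A,h$. So, for even basis classes, $(\mathrm U_g)$ and (a)--(c) imply
\begin{equation}\label{eq:Xbound}
\int_{\Mbar_{g,n}}\Omega^t_{g,n}(\gamma_1z^{k_1},\dots,\gamma_nz^{k_n})=\bO_{2-2g+\sum_i(\wt(\gamma_iz^{k_i})-3)} .
\end{equation}
For the term $F_0^{\mathrm{cl}}$ this uses $L^2=0$. In particular the quantum product respects weights. The leading parts of $A\star$ and $L\star$ preserve the span of $\one,A,L,L^\vee,A^\vee,\pt$, because $ALh=0$. They act on it universally, by $(\mathrm U_0)$ and $A^2L=-\frac12$.

Write $\nabla_\theta,\nabla_\delta,\nabla_y$ for the connection along $\theta,\partial_\delta,y\partial_y$. Let $\sN_X$ be the span of $A,L^\vee,A^\vee,\pt$.

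\begin{proposition}\label{prop:X}
After rescaling $v$ by a constant, the following hold on the block $X$.
\begin{enumerate}
\item We may take $\tau_X=t+\tau_3\pt$. The function $\tau_3$ and the coefficients of $v_X$ lie in $\sA[[y]]$, and $c_X=I_0/I_c$.
\item The vector $v_X$ is $\bO_0$ and universal. The operators $z\nabla_\delta$ and $z\nabla_y$ raise weights by $1$ and $3$, and they preserve universality.
\item Modulo $\sN_X$, the leading parts of $v_X$, $z\nabla_\delta$ and $z\nabla_y$ are $\one$, $z\partial_\delta$ and $zy\partial_y+L$.
\end{enumerate}
\end{proposition}

\begin{proof}
We turn $\Gamma$ into a differential operator, as in \cite[Section~2.3]{CGYZ}. Expand
\[
\mathfrak g(\nu+\lambda)+\mathfrak g(\nu-\lambda)=c'+\frac{c''-\nu\log(-\lambda^2)}z+G(\nu),\qquad G(\nu)=\frac{\nu^3}{3\lambda^2z}+\cdots,
\]
with $c',c''$ constant. The omitted monomials $\nu^iz^{l-1}$ have $l=0$ and $i\ge5$, or $l=1$ and $i\ge2$, or $l\ge2$ and $i\ge1$. The difference equation for $\mathfrak g$ gives
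\[
\Gamma I^W|_X=e^{G(mz\theta)}I^X+q^{P/z}y^{L/z}R ,
\]
up to a constant factor and a factor $e^{\gamma/z}$ with $\gamma$ a constant combination of $\one$ and $h$. The latter only shifts $\tau_X$, and affects neither $U$ nor the vertex correlators. We have $R=0$ for $X_{2d}$. For $X_\loc$ the nonconstant terms of $I^X$ are divisible by $D$, and $HD=PD$; so $R=e^{G(H)}-e^{G(P)}$. This is a multiple of $h$, and $S_t$ acts on multiples of $h$ by $q^{P/z}y^{L/z}$. By \eqref{eq:mirror} we get
\[
\Gamma I^W|_X=S_t\,\hat v,\qquad\hat v=e^{G(mz\nabla^t_\theta)}(I_0\one)+R,
\]
where $\nabla^t$ is the connection at the shift $t$.

We have $e^{G(mz\theta)}\in1+z^2\CC[\theta][[z]]$. The component of $(\nabla^t_\theta)^n(I_0\one)$ in $H^{2i}$ is proportional to $z^{-i}$. Hence the only polar term of $\hat v$ is a multiple of $\pt/z$. Call it $I_0\tau_3\,\pt/z$. Then $e^{-\tau_3\pt/z}\hat v$ is a power series in $z$. By uniqueness it is $U\one$ on this block, up to the constant factor. Taking $v_X=I_c^{-1}e^{-\tau_3\pt/z}\hat v$ proves (1).

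By Lemma~\ref{lem:periods},
\[
\partial_\delta t=(\partial_\delta\fa)A+\bO_2,\qquad y\partial_yt=L+(y\partial_y\fa)A+\bO_4 .
\]
This proves the assertions about the operators for $\nabla^t$. The omitted monomials of $G(mz\nabla_\theta^t)$ raise weights, and $R=\bO_1$. By the choice of $\lambda$ in \eqref{eq:norm},
\[
I_c^{-1}\hat v=\exp\big(-\tfrac13z^2(\nabla^t_\delta)^3\big)\one+\bO_1 .
\]
This is universal, and its leading part is $\one$ modulo $\sN_X$. So $\tau_3\pt$ is $\bO_3$ and universal, and (2) and (3) follow.
\end{proof}

We keep this normalization of $v$. For $X_\loc$, the same computation shows that $Uh$ and $U(hL)$ are constant multiples of $e^{G(H)}h$ and $e^{G(H)}hL$. They are supported on the block $X$. Their leading parts, and their values at $z=0$, are nonzero multiples of $h$ and $h^\vee$.

\subsection{The $\PP^1$ blocks}

Write $\tau_\alpha=\mathsf u_\alpha+\mathsf s_\alpha L$. The theory of the block depends only on its Novikov variable $Q_\alpha=e^{\mathsf s_\alpha}$, which is divisible by $y$. Put $p_\alpha=\theta\mathsf u_\alpha|_{y=0}$.

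\begin{proposition}\label{prop:P1}
The $p_\alpha$ are the $2m$ functions $\pm\frac\lambda m\sqrt{1-\zeta\xi}$ with $\zeta^m=1$. The coefficients of $Q_\alpha$, $\theta\tau_\alpha$, $y\partial_y\tau_\alpha$, $v_\alpha$ and $c_\alpha^{-1}$ lie in $\sA[[y]]$. They are regular if $\zeta\ne1$.

Label the two blocks with $\zeta=1$ by $\pm$, so that $\partial_\delta\mathsf u_\pm|_{y=0}=\pm\sqrt\delta+\bO_2$. On these blocks:
\begin{enumerate}
\item $Q_\pm$ is $\bO_6$ and universal. The operators $z\nabla_\delta$ and $z\nabla_y$ raise weights by $1$ and $3$, and they preserve universality.
\item There are constants $\gamma_\pm\ne0$ such that $\gamma_\pm^{-1}v_\pm$ is $\bO_0$ and universal, and $c_\pm|_{y=0}=\gamma_\pm\delta^{-1}+\bO_{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1.} \emph{The case $y=0$.}
By \eqref{eq:birk}, the $\alpha$-component of $\Gamma I^{W,\circ}$ has the form $\Psi=e^{\tau^\circ/z}v^\circ$, with $v^\circ$ an invertible power series in $z$. So $p=z\theta\log\Psi$ is a power series in $z$, $L$ and $\xi$. Multiplying \eqref{eq:PFW} by $z^{\mathsf n}\Psi^{-1}$ gives a polynomial differential equation of Riccati type for $p$. Each derivative in it comes with a factor $z$. Modulo $z$ and $L$ it reads
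\[
p^{\mathsf n}\big((1-m^2p^2/\lambda^2)^m-x\big)=0 .
\]
Since $p_\alpha=\pm\lambda/m$ at $\xi=0$, the function $p_\alpha$ is one of the stated roots. Multiplying $\xi$ by $m$-th roots of unity permutes the blocks of each $B_\pm$ transitively. So each root occurs once.

The root $p_\alpha$ is simple on $\mathbb D\setminus\{0\}$. The equation therefore determines the other coefficients of $p$ recursively, as rational functions of $\xi$ and $p_\alpha$ without poles there. They are power series in $\xi$, so they are holomorphic on $\mathbb D$. If $\zeta\neq1$, the root remains simple at $\xi=1$, and they are regular. We recover $\tau^\circ$ and $v^\circ$ by integrating
\begin{equation}\label{eq:recover}
\theta\tau^\circ=p|_{z=0},\qquad\theta\log v^\circ=(p-p|_{z=0})/z .
\end{equation}

\noindent\textbf{Step 2.} \emph{The leading part at $y=0$ when $\zeta=1$.}
Give multiplication by $L$ weight $3$. The coefficient of $\theta^{\mathsf n-1}$ in $\mathfrak p-\mathfrak q$ is $\frac32-\mathsf n-2\rho$. By \eqref{eq:norm}, the lowest weight part of the operator in \eqref{eq:PFW} is thus a nonzero multiple of
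\[
\partial_\delta^{\mathsf n-1}\circ\mathcal Q,\qquad\mathcal Q=\delta\partial_\delta+2\rho-\tfrac12-z^2\partial_\delta^3 .
\]
Write the Riccati equation in terms of $\pi=z\partial_\delta\log\Psi$. If $\pi$ is given weight $1$, all its monomials have weight at least $\mathsf n+2$. Modulo $z$ and $L$, its leading part is $\pi^{\mathsf n}(\delta-\pi^2)$. So the factor by which we divide in the recursion has weight exactly $\mathsf n+1$. By induction $\pi=\bO_1$, and the formal solution $\bar\Psi=\exp(z^{-1}\int\bar\pi\,d\delta)$ satisfies $\partial_\delta^{\mathsf n-1}\mathcal Q\bar\Psi=0$.

The operator $\bar\Psi^{-1}\circ z\partial_\delta\circ\bar\Psi$ is invertible on power series in $z$. Hence $\mathcal Q\bar\Psi=0$. This equation does not depend on $X$, and it determines
\[
\bar\pi=\pm\sqrt\delta+\frac{L-z}\delta+\cdots .
\]
Now integrate \eqref{eq:recover}. A constant of integration in the coefficient of $z^iL^l$ in $\log v^\circ$ has weight $3(i+l)$. It affects the leading part only when $i=l=0$. This proves (2) at $y=0$.

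\smallskip
\noindent\textbf{Step 3.} \emph{Positive powers of $y$.}
We have $S^{\PP^1}_{\tau_\alpha}=e^{\tau_\alpha/z}\Sigma(Q_\alpha)$, where $\Sigma(Q)=1+O(Q)$. The operator $\Sigma(Q)$ is homogeneous of weight $0$ if $\wt Q=6$. Write $\tau_\alpha=\tau^\circ+L\log y+\tau'$, with $\tau'$ divisible by $y$. Then \eqref{eq:B} becomes
\begin{equation}\label{eq:rec}
\fB\big(\theta+z^{-1}\theta\tau^\circ\big)v^\circ=e^{\tau'/z}\,\Sigma(Q_\alpha)\,v_\alpha .
\end{equation}
We have $\Sigma(Q)\one=\one+Q(L+z)^{-2}+O(Q^2)$. Comparing coefficients of $yz^{-2}\one_\alpha$ gives
\[
Q_\alpha=\epsilon\,p_\alpha^2\,y\,e^{\mathsf s'},
\]
where $\mathsf s'$ is the coefficient of $L$ in $\tau'$. For $\zeta=1$ we have $\epsilon p_\alpha^2y=16\mu\delta+\bO_7$.

Let $\tau'_k$ and $v_k$ be the coefficients of $y^k$ in $\tau'$ and $v_\alpha$. The coefficient of $y^k$ in \eqref{eq:rec} expresses $z^{-1}\tau'_kv^\circ+v_k$ through lower order coefficients. Its $z^{-1}$ term determines $\tau_k'$, after division by $v^\circ|_{z=0}$. Its nonnegative part then determines $v_k$. This recursion preserves $\sA$, and it preserves regularity when $\zeta\neq1$. When $\zeta=1$ it respects weights, and its leading part is universal once $v^\circ$ is divided by $\gamma_\pm$. So $\tau'/z$ and $\gamma_\pm^{-1}v_\pm$ are $\bO_0$ and universal. Since $L\star L=Q_\pm$, this proves (1) and (2).
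\end{proof}

\section{Change of propagator and the proof of Theorem~\ref{thm:univ}}\label{sec:prop}

Decompose $\sH=\sH^\sing\oplus\sH^\reg$. The summand $\sH^\sing$ consists of $H^{\mathrm{even}}(X)$ and the blocks $\pm$. The summand $\sH^\reg$ consists of $H^3(X)$ and the other $\PP^1$ blocks.

\subsection{Analytic continuation}

\begin{proposition}\label{prop:cont}
The entries of $U$ lie in $\sA[[y,z]]$, and its components in $\sH^\reg$ are regular. Moreover $F_g\in\sA[[y]]$ for all $g\ge1$.
\end{proposition}

\begin{proof}
On $H^3(X)$ the operators $(\partial\tau_X)\star$ vanish. Setting $z=0$ in $z\nabla\circ U=U\circ z\nabla$ shows that $(\partial\tau)\star$ vanishes on the odd part of $\sH_W$. So $U$ is independent of $x$ and $y$ on the odd part.

On the even part, let $\mathsf M$ be the square matrix with columns
\[
(z\nabla_\theta)^i(z\nabla_y)^l\one_W,\qquad0\le i\le2m+2,\quad l=0,1,
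\]
together with $h$ and $hL$ for $X_\loc$. By Lemma~\ref{lem:poly} its entries lie in $\CC[\xi][[y]][z]$. The columns of $U\mathsf M$ are, up to constants, the same derivatives of $v$, together with $Uh$ and $U(hL)$. By Section~\ref{sec:genus0} they lie in $\sA[[y,z]]$, and their components in $\sH^\reg$ are regular.

Set $z=y=0$. Then $z\nabla_y$ is multiplication by $L$, and the even part of $\sH$ is free over $\CC[L]/(L^2)$. Modulo $L$, the operator $z\nabla_\theta$ is $p_\alpha$ on the block $\alpha$. On $X$ it is $(\theta t^\circ)P\star$ plus a term of higher degree, and its cube is zero. Since $P^2L\ne0$, a Vandermonde computation shows that $\det(U\mathsf M)$ is a nonzero constant times the square of
\begin{equation}\label{eq:det}
(c_X\,\theta t^\circ)^3\prod_\alpha c_\alpha p_\alpha^3\prod_{\alpha<\alpha'}(p_\alpha-p_{\alpha'}).
\end{equation}
This has no zeros on $\mathbb D\setminus\{0\}$. Its order in $\Delta$ at $\xi=1$ is $-\frac32-2+3+\frac12=0$.

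As $U(0)$ is an isometry, $\det U(0)$ is constant. So $\mathsf M^{-1}$ is regular and has entries in $\sA[\xi^{-1}][[y,z]]$. The assertions about $U=(U\mathsf M)\mathsf M^{-1}$ follow, because $U$ has no negative powers of $\xi$.

Finally consider the graph with a single vertex, labeled $X$, and no edges. Every monomial $\gamma z^k$ of $zv'$ has $\deg\gamma+k\ge2$, and every monomial of $z\nabla v_X$ has $\deg\gamma+k\ge1$. So only the term $l=0$ of \eqref{eq:vertex} contributes to
\begin{equation}\label{eq:single}
\langle z\nabla v_X\rangle_1=\partial\Big(F_1+F_1^{\mathrm{cl}}-\frac{\chi(X)}{24}\log c_X\Big),\qquad
\langle\ \rangle_g=c_X^{2-2g}(F_g+F_g^{\mathrm{cl}})\quad(g\ge2).
\end{equation}
All other graphs in $\cG^V_1(z\nabla_\theta v)$ and $\cG_g^V$ involve $X$ only in lower genus. By Theorem~\ref{thm:loc}, Lemma~\ref{lem:poly} and induction, $F_g\in\sA[[y]]$.
\end{proof}

All identities of Theorem~\ref{thm:loc} can now be expanded in $\sK$.

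\subsection{The new propagator}

The propagator $V$ depends on the global geometry of $W$. In genus one, the constants $\chi(X)$ and $c_2(X)\cdot L$ also enter \eqref{eq:Xbound} at leading order, and they are not universal. The next proposition removes both dependences. Its part (3) is a leading order version of \cite[Section~3.1]{CGYZ}.

Let $v^\sing$ be the component of $v$ in $\sH^\sing$. Let $\sN$ be the sum of $\sN_X$ and the blocks $\pm$.

\begin{proposition}\label{prop:V}
After changing the sign of $U$ on the blocks $\pm$ if necessary, $v^\sing=\bO_0$ is universal. There is a symmetric $V'\in(\sH^\sing)^{\otimes2}\otimes\sK[[z,z']]$ such that:
\begin{enumerate}
\item the sums $\cG_1^{V'}(z\nabla_\delta v^\sing)$ and $\cG_g^{V'}$, for $g\ge2$, are regular;
\item $V'$ is $\bO_4$ and universal;
\item the leading part of $V'$ takes values in $\sN\otimes\sN$.
\end{enumerate}
\end{proposition}

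\begin{proof}
\noindent\textbf{Step 1.} \emph{The constants $\gamma_\pm$.}
Let $\sL$ be the image under $U$ of the regular vectors of $\sH_W\otimes\sK[[z]]$. It contains $v$ and is stable under $z\nabla_\delta$ and $z\nabla_y$. The pairing of any two of its elements is regular.

The components of $U$ in $\sH^\reg$ are regular, and $U^{-1}(z)=U^*(-z)$. So $\sL$ contains all regular vectors of $\sH^\reg$. It is therefore the direct sum of these and of a module $\sL_0$ supported on $\sH^\sing$. In particular $\sL_0$ contains the vectors
\[
e_{i,l}=(z\nabla_\delta)^i(z\nabla_y)^lv^\sing=\bO_{i+3l},\qquad0\le i\le4,\quad l=0,1 .
\]

The pairings $(e_{0,0},e_{0,1})=\bO_{-4}$ and $(e_{0,0},e_{1,1})=\bO_{-3}$ are regular, so their leading parts vanish. At $z=y=0$ the blocks $\pm$ contribute $(\gamma_+^2+\gamma_-^2)\delta^{-2}$ and $(\gamma_+^2-\gamma_-^2)\delta^{-3/2}$ to these leading parts. The contributions of $X$ are universal by Proposition~\ref{prop:X}. Thus $\gamma_\pm^2$ does not depend on $X$. After a change of sign neither does $\gamma_\pm$. Then all the $e_{i,l}$ are universal.

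\smallskip
\noindent\textbf{Step 2.} \emph{A basis.}
For $X_\loc$, add $Uh=\bO_2$ and $U(hL)=\bO_5$ to the list of the $e_{i,l}$. Write the resulting list as $e_\iota=\bO_{n_\iota}$. The Gram matrix $(e_\iota,e_{\iota'})=\bO_{n_\iota+n_{\iota'}-7}$ is regular. The mean of the $n_\iota$ is $7/2$, so the Gram determinant is $\bO_0$. Its leading part is its value at $z=y=\delta=0$.

At $z=y=0$ this determinant is a regular unit times the fourth power of \eqref{eq:det}, with $\alpha$ restricted to $\pm$. That expression has order $0$ in $\Delta$. So the Gram matrix has a regular inverse. In other words, the inverse $\eta_0^{-1}$ of the pairing on $\sH^\sing$ is
\begin{equation}\label{eq:diag}
\eta_0^{-1}=\sum_{\iota,\iota'}g^{\iota\iota'}(z)\,e_\iota(z)\otimes e_{\iota'}(-z),
\end{equation}
where $g^{\iota\iota'}(z)=g^{\iota'\iota}(-z)$ is regular and $\bO_{7-n_\iota-n_{\iota'}}$. The leading parts $\bar g^{\iota\iota'}$ are obtained by inverting the Gram matrix of the $\bar e_\iota$.

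\smallskip
\noindent\textbf{Step 3.} \emph{Definition of $V'$.}
Let $J=\{(0,0),(0,1)\}$. Put
\[
z_{\iota\iota'}=\begin{cases}-z'&\text{if }\iota\in J,\ \iota'\notin J,\\ z&\text{if }\iota\notin J,\ \iota'\in J,\\ (z-z')/2&\text{otherwise,}\end{cases}
\]
and define
\begin{equation}\label{eq:V'}
V'=\frac1{z+z'}\Big(\sum_{\iota,\iota'}g^{\iota\iota'}(z_{\iota\iota'})\,e_\iota(z)\otimes e_{\iota'}(z')-\eta_0^{-1}\Big).
\end{equation}
The numerator is symmetric, and it vanishes at $z'=-z$ by \eqref{eq:diag}.

Both $\eta^{-1}-\eta_0^{-1}$ and the sum in \eqref{eq:V'} are images under $U(z)\otimes U(z')$ of regular bivectors. Hence so is $(z+z')(V'-V)$. The corresponding regular bivector vanishes at $z'=-z$. Therefore $V'=V+(U\otimes U)E$ with $E$ regular.

Expand each edge of $\cG^{V'}$ in this way, and first sum over the edges carrying $V$. By Theorem~\ref{thm:loc}, for legs in $\sL$ we obtain, up to constants, a finite graph sum with edges $E$ and with ancestor correlators of $W$ at the vertices. It is regular by Lemma~\ref{lem:poly}. This proves (1).

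\smallskip
\noindent\textbf{Step 4.} \emph{The leading part.}
The numerator of \eqref{eq:V'} is $\bO_7$, so $V'=\bO_4$. For $X_\loc$, the leading parts of the two extra vectors are constant multiples of $h$ and $h^\vee$. They are orthogonal to all the $\bar e_{i,l}$. So their terms cancel the part $h\otimes h^\vee+h^\vee\otimes h$ of $\eta_0^{-1}$. What remains depends only on the $\bar e_{i,l}$. This proves (2).

By Proposition~\ref{prop:X}(3), modulo $\sN$ we have $\bar e_{0,0}\equiv\one_X$ and $\bar e_{0,1}\equiv L$, and every other $\bar e_{i,l}$ is zero. Reduce the leading part of \eqref{eq:diag} modulo $\sN$ in both factors. Since $\one_X$ and $L$ span an isotropic subspace, we find $\bar g^{\iota\iota'}=0$ for $\iota,\iota'\in J$.

Now reduce the leading part of the numerator of \eqref{eq:V'} modulo $\sN$ in the first factor. In the sum only the terms with $\iota\in J$ and $\iota'\notin J$ remain, so the result is independent of $z$. It vanishes at $z=-z'$, hence identically. By symmetry this proves (3).
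\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}}

\begin{lemma}\label{lem:vertex}
Let $f_i=\bO_{n_i}$ be even universal vectors on one of the blocks $X,+,-$. If the block is $X$, assume $(\mathrm U_g)$, and assume that some $\bar f_i$ takes values in $\sN_X$. Then $\langle f_1,\dots,f_n\rangle_g$ is $\bO_{2-2g+\sum(n_i-3)}$ and universal.
\end{lemma}

\begin{proof}
The additional insertions $zv'$ in \eqref{eq:vertex} are $\bO_3$ and universal, so they can be treated like the $f_i$.

On $X$ we have $c_X=1+\bO_1$, and the bound is \eqref{eq:Xbound}. In each term of the leading part some insertion is $A$ or has degree at least $2$, and none is $h$ or $h^\vee$. So case (b) of Section~\ref{sec:X} does not occur. Case (a) is universal. In case (c) some insertion is $A$, and the derivative of $F_g$ is universal by $(\mathrm U_g)$. The classical terms $A^3$ and $c_2(X)\cdot A$ have weight $0$ where the bound is $-1$, so they do not enter the leading part. The only other classical term is $A^2L=-\frac12$.

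On a block $\pm$, consider the term of degree $k$ with $n'$ monomial insertions $\gamma_iz^{k_i}$. It is an invariant of $\PP^1$ times $Q_\pm^kc_\pm^{2-2g-n'}$. This factor is $\bO_{6k+2(2g-2+n')}$ and universal. The dimension constraint is $\sum(\deg\gamma_i+k_i-1)=2g-2+2k$, and $\wt(\gamma_iz^{k_i})=2+3(\deg\gamma_i+k_i)$. Therefore
\[
6k+2(2g-2+n')=2-2g+\sum_i\big(\wt(\gamma_iz^{k_i})-3\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
We prove $(\mathrm U_g)$ by induction; $(\mathrm U_0)$ is known. Let $g\ge2$, and consider the regular sum $\cG_g^{V'}$.

Since $V'$ is supported on $\sH^\sing$, a $\PP^1$ block in $\sH^\reg$ occurs only in a graph without edges. Such a graph is regular by Proposition~\ref{prop:P1}. The graph without edges labeled $X$ contributes $c_X^{2-2g}(F_g+F_g^{\mathrm{cl}})$ by \eqref{eq:single}.

In every other graph, each vertex labeled $X$ has genus less than $g$ and meets an edge. By Proposition~\ref{prop:V} and the induction hypothesis, Lemma~\ref{lem:vertex} applies to all the vertices. If they have genera $g_i$ and there are $n$ edges, the contribution is universal, of weight at least
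\[
\sum_i(2-2g_i)+n(4-6)=2-2g .
\]
Regular terms are $\bO_0$, and $2-2g<0$. As $c_X=1+\bO_1$, we conclude that $F_g$ is $\bO_{2-2g}$ and universal. This gives $(\mathrm U_g)$.

For $g=1$ apply the same argument to $\cG_1^{V'}(e_{1,0})$. By \eqref{eq:single} and Lemma~\ref{lem:periods}, the graph without edges labeled $X$ contributes $\partial_\delta F_1+\bO_{-1}$. The other graphs are $\bO_{-2}$ and universal, and hence so is $\partial_\delta F_1$. Integrating in $\delta$ shows that $F_1$ is $\bO_0$ and universal up to an additive constant. This gives $(\mathrm U_1)$.

It remains to extract the coefficient of $e^{kt_2}$. We have $F_g\in\sA[[y]]$ for $g\ge1$, and $\partial_{t_2}F_0\in\sA[[y]]$. Invert the mirror map order by order in $y$. Since $\partial/\partial t^\circ=I_0^\circ\sqrt\Delta\,\theta$ preserves $\sA$, Taylor's formula gives
\begin{equation}\label{eq:Fgk}
F_{g,k}(t^\circ(x))\in e^{-k\sigma^\circ(x)}\sA .
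\end{equation}
This function is a power series in $x$, so it is holomorphic on $\CC\setminus[1,\infty)$. The image of that set under $e^{t^\circ}$ contains the open disc of radius $e^{t_c}$. This proves convergence. By \eqref{eq:Fgk}, the formal expansion of $F_{g,k}$ at $a=0$ is asymptotic. The assertion about the leading term is $(\mathrm U_g)$, applied to $F_g$ if $g\ge2$ and to $\partial_{t_2}^3F_g$ if $g\le1$.
\end{proof}

\section{Nekrasov's function and the proof of Theorem~\ref{thm:main}}\label{sec:final}

\subsection{The local model}

We use two known formulas for local $\PP^1\times\PP^1$. Both follow from the topological vertex \cite{LLLZ}. The first is
\[
N_{g,j,0}=-\frac{|B_{2g}|}{g\,(2g-2)!}\,j^{2g-3}\qquad(g\ge2).
\]
Since $a=-t_1$ here, it gives $F_{g,0}=f_{g,0}\,a^{2-2g}+O(a^{3-2g})$.

The second is the geometric engineering identity of \cite{IK,EK,Zhou}. It states that
\[
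\exp\Big(\sum_{g\ge0}\sum_{k\ge1}(-\hbar^2)^{g-1}F_{g,k}(t_1)\,e^{kt_2}\Big)
\]
is obtained from \eqref{eq:Z} by replacing each linear factor $\nu$ with $2\sinh(\nu/2)$, and $\Lambda^4$ with $e^{t_2-t_1}$. Expand the coefficient of $e^{kt_2}$ in its logarithm into homogeneous rational functions of $(a,\hbar)$. The expansion starts in degree $-4k$, with the coefficient of $\Lambda^{4k}$ in $\log Z$. Expanding in $\hbar/a$ gives
\[
F_{g,k}=f_{g,k}\,a^{-r}+O(a^{1-r}),\qquad r=2g-2+4k .
\]

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

The common coefficient in Theorem~\ref{thm:univ} is therefore the constant $f_{g,k}$. For $X_8$ and $X_{12}$ we obtain, for some $M$,
\begin{equation}\label{eq:final}
F_{g,k}(t_1)=f_{g,k}K^ka^{-r}+O\big(|a|^{1-r}|\log a|^M\big).
\end{equation}
This proves Conjecture~\ref{conj}.

Now regard $F_{g,k}$ as a function of $Q=e^{t_1}$. By \eqref{eq:domain} and \eqref{eq:Fgk}, it is holomorphic near every point of the closed disc $|Q|\le e^{t_c}$ other than $e^{t_c}$. By \eqref{eq:wr}, $\sqrt\Delta$ is a holomorphic coordinate at $Q=e^{t_c}$. The expansions in the definition of $\sA$ converge. So $F_{g,k}$ extends to a neighborhood of $e^{t_c}$ slit along $[e^{t_c},\infty)$, and \eqref{eq:final} holds there. Since $a^2=-2\kappa(t_c-t_1)^2$, it reads
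\[
F_{g,k}=\frac{f_{g,k}K^k}{(-2\kappa)^{r/2}}\,s^{-r}+O\big(|s|^{1-r}|\log s|^M\big),\qquad s=1-Qe^{-t_c}.
\]
For a function holomorphic on such a slit domain, the transfer theorem of \cite{FO} shows that the error term contributes $O(e^{-jt_c}j^{r-2}(\log j)^M)$ to the coefficient of $Q^j$. The coefficient of $Q^j$ in $s^{-r}$ is $\binom{j+r-1}{r-1}e^{-jt_c}$. This gives the asymptotic formula. \qed

\end{document}
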